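\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\newcommand{\Ball}{\mathbb B}
\newcommand{\W}{\mathcal W}
\newcommand{\Hd}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Uc}{\mathcal U}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{Smooth approximation of integral curvature varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every integral curvature $2$-varifold of finite mass with square integrable second fundamental form is a strong limit of smooth branched immersions of closed surfaces. It is also a limit of smooth closed embedded surfaces whose Willmore energies converge. No smallness of the energy or the multiplicity is assumed. Consequently, the Willmore functional has no Lavrentiev gap on curvature varifolds, and their total Gauss curvature is an integer multiple of $2\pi$. Strong approximation holds in every dimension $m$ for curvature in $L^p$, $p\ge m$, with an upper density bound assumed if $p=m\ge3$. The main tool is a linear estimate for the distance from a curvature varifold to a finite sum of planes.
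\end{abstract}
\maketitle

\section{Introduction}

For a closed surface $\Sigma$ in $\R^n$ with second fundamental form $B$ and mean curvature $H=\operatorname{tr}B$, the Willmore energy is
\[
\W(\Sigma)=\frac14\int_\Sigma|H|^2\dd\Hd^2 .
\]
To minimize such an energy by the direct method, one needs a class of generalized surfaces. The \emph{parametric} approach uses $W^{2,2}$-conformal immersions, possibly with finitely many branch points \cite{KL,Riv}. The \emph{ambient} approach \cite{Sim93} treats surfaces as measures. A natural class for it is that of Hutchinson's integral curvature varifolds \cite{H1}, which are defined through integration by parts. As for Sobolev functions, one must then ask whether the weak objects are limits of smooth ones, with convergence of the energy. Mollification is not available, because the sheets of a curvature varifold may touch, merge and be permuted along complicated sets.

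If $B\in L^p$ with $p$ larger than the dimension $m$, Hutchinson \cite{H2} proved that the varifold is locally a sum of graphs of multiple-valued $C^{1,\alpha}$ functions; see Aiex \cite{Aiex} for a corrected proof. Ambrosio, Gobbino and Pallara \cite{AGP} studied approximation by locally finite sums of graphs, and showed that a curvature varifold need not itself be such a sum. At the critical exponent $p=m=2$, the known results rest on unit density. Bi and Zhou \cite{BZ} parametrized and approximated varifolds with density ratio close to one and small Willmore energy. Building on this, Rupp and Scharrer \cite{RS} proved that a curvature varifold with $B\in L^2$ and $\W<8\pi$ is a conformally embedded closed surface, and deduced smooth approximation and a Gauss--Bonnet theorem. They showed that their parametrization fails above $8\pi$. They also recorded the general approximation problem as open \cite[\S5.3]{RS} and raised the question whether the total Gauss curvature is always quantized \cite[\S5.2]{RS}.

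We settle both questions for curvature varifolds with $B\in L^2$, without any energy threshold. Write $P$ for the tangent plane. We say that $\mu_j\to\mu$ \emph{strongly in $L^p$} if
\[
\int F(x,P_{\mu_j},B_{\mu_j})\dd\mu_j\to\int F(x,P_\mu,B_\mu)\dd\mu
\]
for every continuous $F$ that has compact support in $x$ and satisfies $|F|\le C(1+|B|^p)$. A \emph{smooth branched immersion} of a closed surface is an immersion except at finitely many points, near which it is $\zeta\mapsto\zeta^k$ followed by a smooth embedding. Closed surfaces need not be connected or orientable.

\begin{theorem}\label{thm:branched}
Let $\mu$ be an integral curvature $2$-varifold in $\R^n$ with $\mu(\R^n)<\infty$ and $B\in L^p(\mu)$, $2\le p<\infty$. Then there are smooth branched immersions of closed surfaces whose varifolds converge to $\mu$ strongly in $L^p$.

Approximation cannot be improved to parametrization: for every $\varepsilon>0$ there is such a varifold in $\R^3$, with $B\in L^\infty$ and $\W<8\pi+\varepsilon$, that is not induced by any branched $W^{2,2}$-conformal immersion of a closed surface.
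\end{theorem}

For the Willmore energy, both the branch points and the self-intersections can be removed, even in $\R^3$.

\begin{theorem}\label{thm:embedded}
Let $n\ge3$ and let $\mu$ be an integral curvature $2$-varifold in $\R^n$ with $\mu(\R^n)<\infty$ and $B\in L^2(\mu)$. Then there are smooth closed embedded surfaces $\Sigma_j\subset\R^n$ with
\[
\Sigma_j\to\mu\ \text{ as varifolds},\qquad \W(\Sigma_j)\to\W(\mu).
\]
\end{theorem}

Thus the relaxation of $\W$ from embedded surfaces equals $\W$ on all these varifolds. The genus of $\Sigma_j$ is not controlled. The hypothesis on $B$ cannot be weakened to $H\in L^2$, see Section~\ref{sec:further}.

Theorem~\ref{thm:branched} comes from a local result in all dimensions. Call a varifold \emph{locally smooth} if near every point it is a finite sum of smooth submanifolds without boundary. This is the type of approximation considered in \cite{AGP}.

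\begin{theorem}\label{thm:general}
Let $2\le m\le p<\infty$ and let $\mu$ be an integral curvature $m$-varifold in an open set $U\subset\R^n$ with $B\in L^p_{\rm loc}(\mu)$. If $p=m\ge3$, assume also that $r^{-m}\mu(\Ball_r(x))$ is bounded for small $r$, locally uniformly in $x$. Then in every open $U'\Subset U$, $\mu$ is a strong $L^p$ limit of locally smooth varifolds.
\end{theorem}

If $\spt\mu$ is compact, the approximations in all three theorems can be taken with support in any given neighborhood of $\spt\mu$. We do not know whether the density bound for $p=m\ge3$ is automatic, and we do not treat $p<m$.

\begin{cor}[Gauss--Bonnet]\label{cor:GB}
Let $\mu$ be as in Theorem~\ref{thm:general}, with compact support. Then
\[
\chi(\mu):=\frac1{\Hd^{n-1}(\mathbb S^{n-1})}\int\!\!\int_{\mathbb S^{n-1}\cap P^\perp}\det{}_P\langle B,\nu\rangle\dd\Hd^{n-m-1}(\nu)\dd\mu
\]
is an integer. In particular, for $\mu$ as in Theorem~\ref{thm:embedded} and $K=\frac12(|H|^2-|B|^2)$,
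\[
\int K\dd\mu\in2\pi\mathbb Z .
\]
The exponent is sharp: the last statement fails if only $B\in L^p$ for all $p<2$.
\end{cor}

The proof shows that the unit normal bundle of $\mu$ is a cycle. Such results were known for $W^{2,m}$-hypersurfaces and their finite unions \cite{SV,Val}. A Gauss--Bonnet formula for $1$-varifolds is given in \cite{BBG}.

Our starting point is Hutchinson's theorem that an integral curvature varifold with $B=0$ is a sum of planes \cite{H2}. Proposition~\ref{prop:rigid} makes it quantitative: the distance to a sum of planes is at most $C\int|B|\dd\mu$. This is related to Menne's Poincar\'e inequality with several medians \cite{M2}, and its proof uses a $BV$ estimate for slices in the spirit of \cite{JS,AK}. We apply it around each face of a fine cubical grid, after a quadratic change of variables that removes most of the curvature. The planes found at neighboring faces cannot be labelled consistently. However, they form nested clusters, and the linear estimate forces the numbers of planes in these clusters to match. This is enough to glue them. The gluing describes a manifold as the zero set of an averaged normal field, as in \cite{FMN}. For Theorem~\ref{thm:embedded} in $\R^3$ we replace self-intersections by Scherk's singly periodic surfaces, following the idea of Traizet \cite{Tra} and Kapouleas \cite{Kap}. The additional task here is to let a row of handles terminate at a branch point.

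Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:planes} contains the rigidity estimate and the gluing, and Section~\ref{sec:desing} the removal of singularities. The theorems are proved in Section~\ref{sec:proofs}. Applications follow in Section~\ref{sec:appl} and the examples showing sharpness in Section~\ref{sec:ex}. Appendix~\ref{app} states the results on varifolds that we quote.

\section{Preliminaries}\label{sec:prelim}

Let $2\le m<n$. We write $\Ball_r(x)$ for open balls and $\G$ for the Grassmannian of $m$-planes in $\R^n$, identified with orthogonal projections. For an integral varifold $\mu=\theta\,\Hd^m\llcorner M$ with approximate tangent plane $P(x)$, and a function $\varphi$ on $U\times\G$, put
\[
\mu(\varphi)=\int\varphi(x,P(x))\dd\mu,\qquad\|\varphi\|=\sup|\varphi|+\Lip\varphi .
\]
The varifold of a submanifold $S$ is $[S]$, and $\Psi_\#\mu$ is the varifold push-forward.

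Following \cite{H1}, $\mu$ is an \emph{integral curvature varifold} if there are $A_{ijk}\in L^1_{\rm loc}(\mu)$ with
\begin{equation}\label{eq:def}
\int\big(P_{ij}\partial_j\varphi+A_{ijk}\partial_{P_{jk}}\varphi+A_{jij}\varphi\big)\dd\mu=0
\qquad\text{for all }\varphi\in C^1_c(U\times\R^{n\times n}).
\end{equation}
By Theorem~\ref{thm:locality}, $\mu$ is carried by countably many $C^2$ submanifolds $M_k$, and $A$ is almost everywhere the tangential derivative of their tangent projections. We let $B$ be the classical second fundamental form of the $M_k$, viewed as a symmetric bilinear map on $\R^n$ with $B=P^\perp B(P\cdot,P\cdot)$. Then $|A|^2=2|B|^2$. For $X\in C^1(U\times\G;\R^n)$, let $\Div_\mu X$ be the tangential divergence on $M_k$ of $x\mapsto X(x,T_xM_k)$. We call $X$ \emph{tangent} if $X(x,P)\in P$.

\begin{lemma}\label{lem:tangent}
Identity \eqref{eq:def} is equivalent to $\int\Div_\mu X\dd\mu=0$ for all tangent $X\in C_c^1(U\times\G;\R^n)$. The push-forward of an integral curvature varifold under a smooth diffeomorphism $\Psi$ is an integral curvature varifold, with the second fundamental form of the submanifolds $\Psi(M_k)$.
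\end{lemma}

\begin{proof}
Identity \eqref{eq:def} says that $\Div_\mu X+\langle H,X\rangle$ integrates to zero for all $X$. On each $M_k$ this expression equals $\Div_\mu(PX)$, which gives the first claim. If $\Psi$ is a diffeomorphism between $C^2$ manifolds with Jacobian $J$, and $Y$ is a $C^1$ tangent field on the image, then
\begin{equation}\label{eq:piola}
\Div\big(J\,(D\Psi)^{-1}\,Y\circ\Psi\big)=J\,(\Div Y)\circ\Psi .
\end{equation}
If $Y$ depends only on point and tangent plane, so does the field on the left. The second claim follows by the area formula.
\end{proof}

For a symmetric bilinear map $\Gamma\colon\R^n\times\R^n\to\R^n$ put $\Gamma_P=P^\perp\Gamma(P\cdot,P\cdot)$. The next lemma straightens submanifolds whose curvature is close to $\Gamma_P$.

\begin{lemma}\label{lem:straight}
Let $\Gamma(x)$ be a smooth field of such maps on $\Ball_\rho(a)$, with $|\Gamma|\le s$ and $|D\Gamma|\le s^2$, where $s\le s_0(n,\rho)$. Let $\Psi(x)=x-\frac12\Gamma(a)(x-a,x-a)$. If $S\subset\Ball_\rho(a)$ is a $C^2$ submanifold and $\tilde B$ is the second fundamental form of $\Psi(S)$, then at corresponding points
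\[
|\tilde B|\le C(|B-\Gamma_P|+s^2),\qquad|B-\Gamma_P|\le C(|\tilde B|+s^2),\qquad C=C(n,\rho).
\]
\end{lemma}

\begin{proof}
Let $\tilde P$ be the tangent plane of $\Psi(S)$. Since $\tilde P^\perp D\Psi P=0$, for $u,v\in P$ we have
\begin{align*}
\tilde B(D\Psi u,D\Psi v)&=\tilde P^\perp\big(D\Psi\,B(u,v)-\Gamma(a)(u,v)\big)\\
&=\tilde P^\perp D\Psi\,(B-\Gamma(a)_P)(u,v)+\tilde P^\perp(D\Psi-I)\Gamma(a)(u,v).
\end{align*}
The last term and $\Gamma(a)-\Gamma(x)$ have size at most $Cs^2$, and $\tilde P^\perp D\Psi$ is nearly an isometry on $P^\perp$.
\end{proof}

\section{Rigidity and gluing}\label{sec:planes}

Let $\A$ be the manifold of affine $m$-planes $L=b+P$, $b\in P^\perp$, with the metric $|P-P'|+|b-b'|$. Let $T(x,P)=x+P\in\A$, so that $b=P^\perp x$. Along a $C^2$ submanifold, the derivative of $(P,b)$ in a tangent direction $w$ is $(D_wP,-(D_wP)x)$. Hence the affine tangent plane $T(x)=T(x,P(x))$ satisfies
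\begin{equation}\label{eq:DT}
|D_wT|\le C(1+|x|)\,|B|\,|w| .
\end{equation}

\begin{proposition}\label{prop:rigid}
Let $\mu$ be an integral curvature $m$-varifold in $\Ball_{5R}(0)$ of mass at most $\Lambda$, and let $e=\int|B|\dd\mu<\infty$. There is a finite family $\Lc$ of affine $m$-planes meeting $\Ball_{2R}(0)$, with repetitions allowed, such that $\#\Lc\le C$ and
\[
\Big|\mu(\varphi)-\sum_{L\in\Lc}[L](\varphi)\Big|\le Ce\,\|\varphi\|
\]
for all Lipschitz $\varphi$ supported in $\Ball_R(0)\times\G$. Here $C=C(n,R,\Lambda)$.
\end{proposition}

\begin{proof}
By scaling we may assume $R=1$.

\emph{Step 1: one chart.} Let $\pi$ be the orthogonal projection onto an $m$-plane, identified with $\R^m$, and let $D$ be the unit ball of $\R^m$. Let $\Uc\subset\A$ be the open set of planes that meet $\Ball_2(0)$ and are graphs over $\R^m$ of slope less than $1$. Points of such planes above $D$ lie in $\Ball_5(0)$. For $y\in D$ define a measure on $\Uc$ by
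\[
\lambda_y=\sum_{x\in M,\ \pi x=y,\ T(x)\in\Uc}\theta(x)\,\delta_{T(x)} .
\]
By the area formula $\int_D\lambda_y(\Uc)\dd y\le\Lambda$, so almost every $\lambda_y$ is a finite sum of Dirac masses.

Let $J(P)$ be the Jacobian of $\pi|_P$, and let $w_i(P)\in P$ satisfy $\pi w_i=e_i$. For $f\in C^1_c(\Uc)$ and $\zeta\in C^1_c(D)$, consider the tangent field
\[
X(x,P)=\zeta(\pi x)\,f(T(x,P))\,J(P)\,w_i(P).
\]
By \eqref{eq:piola}, $Jw_i$ is divergence free on every $C^2$ graph over $\R^m$. So Lemma~\ref{lem:tangent}, \eqref{eq:DT} and the area formula give
\[
\Big|\int_D\lambda_y(f)\,\partial_i\zeta\dd y\Big|\le C\Lip(f)\int|\zeta(\pi x)|\,|B|\dd\mu .
\]
Thus $y\mapsto\lambda_y(f)$ is in $BV(D)$, and its derivative is bounded by $C\Lip(f)\,\nu$, where $\nu$ is the image of the measure $|B|\mu$ under $\pi$. Put
\[
I(y)=\int_D|y-y'|^{1-m}\dd\nu(y'),\qquad\text{so that}\qquad\int_DI\dd y\le Ce .
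\]
The potential estimate \cite[Lemma 7.16]{GT}, which extends to $BV$ by mollification, yields
\begin{equation}\label{eq:slices}
|\lambda_y(f)-\lambda_{y'}(f)|\le C\Lip(f)\,\big(I(y)+I(y')\big)
\end{equation}
for $y,y'$ outside a null set. Using a countable dense set of functions and then mollifying, we can take one null set for all Lipschitz $f$ with compact support in $\Uc$. Choose $y_0$ outside it with $\lambda_{y_0}(\Uc)\le C$ and $I(y_0)\le Ce$, and put $\lambda_\Uc=\lambda_{y_0}$.

Now let $\varphi$ be supported in $\Ball_1(0)\times\G$, with $T(\spt\varphi)\subset\Uc$. For $L\in\Uc$ parallel to $P$, let $x_L(y)$ be its point above $y$ and put $f_y(L)=\varphi(x_L(y),P)/J(P)$. Then $\Lip f_y\le C\|\varphi\|$, and
\[
\mu(\varphi)=\int_D\lambda_y(f_y)\dd y,\qquad[L](\varphi)=\int_Df_y(L)\dd y .
\]
Integrating \eqref{eq:slices} with $y'=y_0$ and $f=f_y$, we obtain
\begin{equation}\label{eq:chart}
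\Big|\mu(\varphi)-\int[L](\varphi)\dd\lambda_\Uc(L)\Big|\le Ce\,\|\varphi\| .
\end{equation}

\emph{Step 2: patching the charts.} The set $\mathcal K$ of planes meeting $\overline{\Ball_1(0)}$ is compact. Cover it by finitely many charts $\Uc_i$ as in Step 1. Choose $\rho_0=\rho_0(n)>0$ so that every closed set of diameter at most $3\rho_0$ that meets $\mathcal K$ lies in one chart. Let $Z$ be the set of all atoms of all $\lambda_{\Uc_i}$; then $\#Z\le C$.

For one of the numbers $\rho=4^{-l}\rho_0$, $0\le l\le(\#Z)^2$, no distance between points of $Z$ lies in $(\rho,4\rho]$. Then $Z$ splits into sets $Z_k$ of diameter at most $\rho$ and mutual distance more than $4\rho$. Put
\[
\psi_k=\big(1-\dist(\cdot,Z_k)/\rho\big)_+,\qquad\psi_0=1-\sum_k\psi_k .
\]
These functions have Lipschitz constant at most $C$, and $\psi_0=0$ on $Z$. For each $k\ge1$ such that $\spt\psi_k$ meets $\mathcal K$, choose a chart $\Uc_{i(k)}\supset\spt\psi_k$. Let $\Lc$ consist of the atoms of $\lambda_{\Uc_{i(k)}}$ in $Z_k$, counted with multiplicity, for all these $k$.

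Let $\varphi$ be supported in $\Ball_1(0)\times\G$, so that $T(\spt\varphi)\subset\mathcal K$. Apply \eqref{eq:chart} to $\varphi\,(\psi_k\circ T)$ in the chart $\Uc_{i(k)}$. Summed over $k\ge1$, this produces $\sum_{\Lc}[L](\varphi)$ up to an error $Ce\|\varphi\|$. Split $\varphi\,(\psi_0\circ T)$ by a fixed partition of unity on $\mathcal K$ subordinate to the charts. For these pieces the integral in \eqref{eq:chart} vanishes, so they contribute at most $Ce\|\varphi\|$.
\end{proof}

We now glue the planes.

\begin{proposition}\label{prop:glue}
Let $\mu$ be as in Theorem~\ref{thm:general}, let $U'\Subset U''\Subset U$, and let $\Gamma$ be a smooth field of symmetric bilinear maps with compact support in $U$. For small $r>0$ there are locally smooth varifolds $\mu_r$ in $U'$, supported within distance $Cr$ of $\spt\mu$, such that $\mu_r\to\mu$ as varifolds in $U'$ and
\begin{equation}\label{eq:glue}
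\limsup_{r\to0}\int_{U'}|B_{\mu_r}-\Gamma_P|^p\dd\mu_r\le C\int_{U''}|B-\Gamma_P|^p\dd\mu .
\end{equation}
The constant $C$ does not depend on $\Gamma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:density} and the hypothesis, $C^{-1}\rho^m\le\mu(\Ball_\rho(x))\le C\rho^m$ for $x\in U''\cap\spt\mu$ and small $\rho$. Dilate by $1/r$, keeping the notation, and put $s=r^{3/4}$. The dilated field is $r\Gamma(r\,\cdot)$, so $|\Gamma|\le s$ and $|D\Gamma|\le s^2$ for small $r$. Constants below depend neither on $\Gamma$ nor on $r$. We write $O(t)$ for a map of $C^2$ norm at most $Ct$ on the bounded region in question.

\emph{Step 1: local models.} The \emph{faces} of the unit grid are the products $\sigma=\prod_i\sigma_i$, where each $\sigma_i$ is a point $\{j\}$ or an interval $[j,j+1]$, $j\in\mathbb Z$. We use only faces within a fixed distance of $U'$. Let $a_\sigma$ be the center of $\sigma$, let $R=16\sqrt n$, and put
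\begin{gather*}
\Psi_\sigma(x)=x-\tfrac12\Gamma(a_\sigma)(x-a_\sigma,x-a_\sigma),\qquad
e_\sigma=s^2+\int_{\Ball_{6R}(a_\sigma)}|B-\Gamma_P|\dd\mu,\\
E_\tau=\max_{\sigma\subset\tau}e_\sigma,\qquad E^*_\sigma=\max_{\tau\supset\sigma}E_\tau .
\end{gather*}
Since $\int|B|^m\dd\mu$ is scale invariant, H\"older's inequality shows that
\begin{equation}\label{eq:small}
\max_\sigma e_\sigma\to0\qquad\text{as }r\to0 .
\end{equation}
By Lemmas~\ref{lem:tangent} and~\ref{lem:straight}, Proposition~\ref{prop:rigid} applies to $(\Psi_\sigma)_\#\mu$ in $\Ball_{5R}(a_\sigma)$ with $e\le Ce_\sigma$. Let $\Lc_\sigma$ be the resulting family of planes, taken empty if $\mu(\Ball_{6R}(a_\sigma))=0$.

If $\sigma\subset\tau$, then $\Psi_\tau-\Psi_\sigma=\ell+O(s^2)$ with $\ell$ affine and $\ell=O(s)$. With $\alpha_{\tau\sigma}=\mathrm{id}+\ell$ and $\alpha_{\tau\tau}=\mathrm{id}$ this gives
\begin{equation}\label{eq:trans}
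\Psi_\tau=\alpha_{\tau\sigma}\circ\Psi_\sigma+O(s^2),\qquad
\alpha_{\rho\tau}\circ\alpha_{\tau\sigma}=\alpha_{\rho\sigma}+O(s^2)\quad(\sigma\subset\tau\subset\rho).
\end{equation}
For $L\in\Lc_\sigma$ write $L^\tau=\alpha_{\tau\sigma}(L)$. Then for $\sigma\subset\tau$ and $\varphi$ supported in $\Ball_{R/2}(a_\tau)\times\G$,
\begin{equation}\label{eq:compare}
\Big|(\Psi_\tau)_\#\mu(\varphi)-\sum_{L\in\Lc_\sigma}[L^\tau](\varphi)\Big|\le CE_\tau\|\varphi\| .
\end{equation}

\emph{Step 2: clusters.} Let $\mathcal J_\tau$ be the disjoint union of the families $\Lc_\sigma$, $\sigma\subset\tau$. Let $\dist_\tau$ be the metric of $\A$ with the origin placed at $a_\tau$. Let $K\ge1$ be a constant to be fixed below. By induction on $\dim\tau$, define $\sim_\tau$ as the smallest equivalence relation on $\mathcal J_\tau$ that contains
\begin{itemize}
\item all relations $\sim_\sigma$ with $\sigma\subsetneq\tau$, and
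\item all pairs $L_1,L_2$ with $\dist_\tau(L_1^\tau,L_2^\tau)\le KE_\tau$.
\end{itemize}
Its classes are the \emph{clusters over $\tau$}. A cluster $c$ over $\sigma$ lies in a unique cluster $c[\tau]$ over each $\tau\supset\sigma$. Since $\#\mathcal J_\tau\le C$, induction and \eqref{eq:trans} show that the planes $L^\tau$, $L\in c$, of a cluster $c$ over $\tau$ form a set of diameter at most $CKE_\tau$. Different clusters have distance more than $KE_\tau$.

For $c$ over $\tau$ put $k(c)=\#(c\cap\Lc_\tau)$. Call $c$ \emph{central} if one of its planes $L^\tau$ meets $\Ball_{R/8}(a_\tau)$. We claim that, for suitable $K$ and small $r$,
\begin{equation}\label{eq:count}
\#(c\cap\Lc_\sigma)=k(c)\qquad\text{if $c$ is a central cluster over $\tau$ and }\sigma\subset\tau .
\end{equation}
Take a fixed cutoff $\zeta\ge0$ supported in $\Ball_{R/2}(a_\tau)$ and equal to $1$ on $\Ball_{R/3}(a_\tau)$. On $\A$ define
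\[
w(L)=\int_L\zeta\dd\Hd^m,\qquad g(L)=\Big(1-\frac{\dist_\tau(L,c)}{KE_\tau}\Big)_+ ,
\]
where $c$ stands for the set of its planes $L^\tau$. For small $r$, all planes in $\spt g$ meet $\Ball_{R/4}(a_\tau)$, so $w\ge C^{-1}$ there. Thus
\[
\varphi(x,P)=\zeta(x)\,(g/w)(T(x,P))
\]
satisfies $\|\varphi\|\le C/(KE_\tau)$, with $C$ independent of $K$. For $L\in\mathcal J_\tau$, the number $[L^\tau](\varphi)$ is $1$ if $L\in c$ and $0$ otherwise. By \eqref{eq:compare}, all the integers $\#(c\cap\Lc_\sigma)$, $\sigma\subset\tau$, lie within $C/K$ of the same real number. Fix $K$ with $C/K<\frac12$. This proves \eqref{eq:count}, and from now on $K$ is absorbed into the constants.

\emph{Step 3: smooth sheets.} Let $\eta\in C_c^\infty((-\frac14,\frac14);[0,1])$ equal $1$ near $0$. On $\R$ define
\begin{align*}
\eta_{\{j\}}&=\eta(\cdot-j),& O_{\{j\}}&=(j-\tfrac12,j+\tfrac12),\\
\eta_{[j,j+1]}&=(1-\eta_{\{j\}}-\eta_{\{j+1\}})\mathbf 1_{[j,j+1]},& O_{[j,j+1]}&=(j+\tfrac14,j+\tfrac34).
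\end{align*}
Taking products gives a smooth partition of unity $\{\eta_\sigma\}$ and an open cover $\{O_\sigma\}$ of $\R^n$ with two properties. On $O_\sigma$, only the $\eta_\tau$ with $\tau\supset\sigma$ can be nonzero. If $O_\sigma\cap O_{\sigma'}\ne\emptyset$, this intersection lies in $O_\tau$ for a face $\tau\supset\sigma\cup\sigma'$.

For each cluster $c$ over $\tau$, choose one of its planes $L^\tau$ and call it $L_c$. Let $N_c$ be its normal projection, choose $b_c\in L_c$, and put $\Phi_c(x)=N_c(\Psi_\tau(x)-b_c)$. For a cluster $c$ over $\sigma$ and $\tau\supset\sigma$, Step 2 gives
\begin{equation}\label{eq:close}
\dist_\tau\big(\alpha_{\tau\sigma}(L_c),L_{c[\tau]}\big)\le CE_\tau,\qquad|N_{c[\tau]}-N_c|\le C(s+E_\tau).
\end{equation}
On $O_\sigma$, let $N^c$ be the spectral projection of $\sum_{\tau\supset\sigma}\eta_\tau N_{c[\tau]}$ for the eigenvalues above $\frac12$. It is smooth and equals $N_c+O(s+E^*_\sigma)$. Define
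\[
\Phi^c=\sum_{\tau\supset\sigma}\eta_\tau\Phi_{c[\tau]},\qquad S_c=\{x\in O_\sigma:N^c(x)\Phi^c(x)=0\}.
\]
To analyze $S_c$, extend these formulas beyond $O_\sigma$ by using $1-\sum_{\tau\supsetneq\sigma}\eta_\tau$ in place of $\eta_\sigma$. Use the coordinate $\xi=\Psi_\sigma(x)$, and let $z=N_c(\xi-b_c)$ be its component normal to $L_c$. As $\xi-z\in L_c$, \eqref{eq:trans} and \eqref{eq:close} give
\[
\Phi_{c[\tau]}=N_{c[\tau]}(\alpha_{\tau\sigma}(\xi)-b_{c[\tau]})+O(s^2)=N_{c[\tau]}\,D\alpha_{\tau\sigma}\,z+O(E_\tau).
\]
Since $N_c$ is injective on the range of $N^c$, the equation of $S_c$ is equivalent to
\[
0=N_cN^c\Phi^c=\big(I+O(s+E^*_\sigma)\big)z+O(E^*_\sigma),
\]
where the matrix acts on the range of $N_c$. Inverting the matrix, we obtain an equation $z=h(\xi)$ with $h$ smooth and $h=O(E_\sigma^*)$. By the contraction principle and the implicit function theorem, $\Psi_\sigma(S_c)$ is the part in $\Psi_\sigma(O_\sigma)$ of a smooth graph over $L_c$ of $C^2$ norm at most $CE^*_\sigma$. In particular, $S_c$ is a relatively closed smooth submanifold of $O_\sigma$. If it is nonempty, then $c$ is central. Lemma~\ref{lem:straight} gives
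\begin{equation}\label{eq:sheet}
|B_{S_c}-\Gamma_P|\le CE^*_\sigma .
\end{equation}

\emph{Step 4: compatibility.} Define
\[
\mu_r=\sum_{c\text{ over }\sigma}k(c)\,[S_c]\qquad\text{in }O_\sigma .
\]
It suffices to check that the definitions in $O_\sigma$ and $O_\tau$ agree when $\sigma\subset\tau$. On $O_\sigma\cap O_\tau$ only faces containing $\tau$ contribute to $\Phi^c$ and $N^c$. Hence
\begin{equation}\label{eq:merge}
S_c=S_{c[\tau]}\qquad\text{in }O_\sigma\cap O_\tau .
\end{equation}
If $c'$ is a cluster over $\tau$ with $S_{c'}\neq\emptyset$, then \eqref{eq:count} gives
\begin{equation}\label{eq:add}
k(c')=\#(c'\cap\Lc_\sigma)=\sum_{c\text{ over }\sigma,\ c[\tau]=c'}k(c).
\end{equation}
So $\mu_r$ is well defined, and it is locally smooth.

\emph{Step 5: estimates.} Only faces within a fixed distance of $\spt\mu$ carry clusters or meet $\spt\mu$. By the lower density bound there are at most $Cr^{-m}$ of them. Let $\varphi$ be supported in $O_\sigma\times\G$. For $L\in c\cap\Lc_\sigma$, Step 3 shows that $|[S_c](\varphi)-[L](\varphi)|\le C(s+E_\sigma^*)\|\varphi\|$. With \eqref{eq:compare} and $\Psi_\sigma=\mathrm{id}+O(s)$, this yields
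\[
|\mu_r(\varphi)-\mu(\varphi)|\le C(s+E^*_\sigma)\|\varphi\| .
\]
Sum over $\sigma$ using a periodic partition of unity subordinate to $\{O_\sigma\}$, and undo the dilation, which multiplies masses by $r^m$. By \eqref{eq:small}, $\mu_r\to\mu$ as varifolds.

Finally, H\"older's inequality gives $e_\sigma^p\le Cs^{2p}+C\int_{\Ball_{6R}(a_\sigma)}|B-\Gamma_P|^p\dd\mu$. Thus \eqref{eq:sheet} and bounded overlap imply
\[
\int_{U'}|B_{\mu_r}-\Gamma_P|^p\dd\mu_r\le Cs^{2p}r^{-m}+C\int_{U''}|B-\Gamma_P|^p\dd\mu .
\]
Undoing the dilation multiplies both integrals by $r^{m-p}$, and $s^{2p}r^{-p}=r^{p/2}\to0$. This proves \eqref{eq:glue}.
\end{proof}

\section{Desingularization}\label{sec:desing}

In this section $m=2$. We say that a surface can be modified \emph{at no cost} into surfaces of some kind if it is a varifold limit of such surfaces, with convergence of the Willmore energy. By a diagonal argument, finitely many such modifications can be composed. Besides $C^2$-small perturbations, we use two local operations.

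\emph{Flattening.} Write a smooth sheet near a point as a graph over its tangent plane, and cut the height off to zero in a disc of radius $\varepsilon$. The change is $C^1$-small and the curvature stays bounded, so this has no cost as $\varepsilon\to0$.

\emph{Twisting.} Let $\mathsf R(t)\in SO(n)$ be a smooth path, equal to $I$ for $t\le0$ and constant for $t\ge1$. Apply the map $x\mapsto\mathsf R\big(N^{-1}\log(\varepsilon/|x|)\big)x$ to a flat sheet through $0$. This rotates each sphere about $0$ rigidly, and near $0$ the sheet becomes the plane rotated by $\mathsf R(1)$. The curvature is at most $C/(N|x|)$ and is supported in $e^{-N}\varepsilon\le|x|\le\varepsilon$. So $\int|B|^2\le C/N$, and there is no cost as $\varepsilon\to0$ and $N\to\infty$.

\begin{lemma}\label{lem:high}
If $n\ge4$, a smooth branched immersion of a closed surface can be modified at no cost into a smooth closed embedded surface.
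\end{lemma}

\begin{proof}
After flattening, and in suitable coordinates, the map is $\zeta\mapsto(\zeta^k,0)\in\mathbb C^2\subset\R^n$ near a branch point. Replace it by $(\zeta^k,\varepsilon\eta(\zeta)\zeta)$, where $\eta$ is a cutoff equal to $1$ near $0$. This is an immersion. It is holomorphic, hence minimal, where $\eta=1$, and elsewhere it is a $C^2$-small perturbation.

Now perturb to general position. For $n\ge5$ we obtain an embedding, and for $n=4$ finitely many transverse double points remain. At each of them flatten both sheets. Twist one sheet through planes transverse to the other until the two are orthogonal; this creates no new intersection. Near the point the surface is now $\{\zeta_1\zeta_2=0\}\subset\mathbb C^2$. Replace it by the minimal surface $\{\zeta_1\zeta_2=\varepsilon\}$, cutting off on a fixed annulus, where the change is $C^2$-small.
\end{proof}

For the rest of the section let $n=3$, with coordinates $(x,y,z)$, and write $w=(x,z)$, $\rho=|w|$ and $\mathcal S=\{z\ge|x|\}$. Fix two positively $1$-homogeneous functions $h,v$ of $w$, even in $x$, such that
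\begin{itemize}
\item $h$ is smooth and positive off the origin, and $h=z$ on $\mathcal S$;
\item $v$ is smooth and positive off the ray $\{x=0,\ z\ge0\}$, and $v=|x|$ on $\mathcal S$.
\end{itemize}
An \emph{end} of a surface is a point near which, in suitable Euclidean coordinates, the surface is
\begin{equation}\label{eq:end}
\{|y|=t\,h(w)\,v(w)\},\qquad t>0 .
\end{equation}
This is a branch point of order two with bounded curvature. Its only self-intersection is the transverse crossing of the sheets $y=\pm tzx$ along the ray.

A compact set is a \emph{generic surface} if each of its points is an end, or has a neighborhood in which the set is a union of at most three smooth sheets in general position. Its double curves are closed or join two ends. They meet each other, or themselves, only at finitely many triple points.

\begin{lemma}\label{lem:generic}
A smooth branched immersion of a closed surface into $\R^3$ can be modified at no cost into a generic surface.
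\end{lemma}

\begin{proof}
Flatten near each branch point, and replace the planar map $\zeta^k$ by the planar map $\zeta^k+\varepsilon\eta(\zeta)\zeta$. It has only simple critical points, and near each of them it is $w=\zeta^2$ in suitable coordinates. The function $(hv)(\zeta^2)$ vanishes on a line. Changing its sign on one side of that line makes it smooth off the origin. Add a small multiple of this function, cut off, as the $y$-component. Every branch point now has the form \eqref{eq:end}.

Translate neighborhoods of the branch points slightly, one at a time, so that the image of each branch point has no other preimage. Finally perturb away from the branch points to obtain normal crossings \cite[Ch.~III, \S3]{GG}.
\end{proof}

\begin{lemma}[Cutting]\label{lem:cut}
Let $q$ be a point at which exactly two smooth sheets of a generic surface cross. At no cost, and within an arbitrarily small ball about $q$, the double curve can be cut, so that its two halves terminate in two new ends. The result is generic and has the same triple points.
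\end{lemma}

\begin{proof}
Flatten both sheets. Twist them about their common line until, near $q$, they are $\{|y|=t|x|\}$ with $t$ small. On each sphere about $q$ the sheets remain distinct great circles, so no new intersection appears.

Fix a function $V(w)$ as follows. It equals $|x|$ for $\rho\ge2$, and it is smooth and positive off the rays $\{x=0,\ |z|\ge1\}$. Near their endpoints it is a rigid copy of $hv$. Near their other points it is $|x|$ times a positive smooth function. Such a $V$ is obtained by a partition of unity. Replace $t|x|$ by $t\varepsilon V(w/\varepsilon)$. This changes the energy by at most $Ct^2$.
\end{proof}

\begin{lemma}[Resolution]\label{lem:scherk}
Let $\gamma$ be a double curve of a generic surface $\Sigma$ that joins two ends and passes through no point twice. At no cost, and within an arbitrarily small neighborhood of $\gamma$, the two sheets crossing along $\gamma$ can be replaced by a smooth embedded surface.
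\end{lemma}

\begin{proof}
Other sheets crossing $\gamma$ are left unchanged and are ignored.

\emph{Step 1: coordinates.} Let $\ell$ be the length of $\gamma$. Take tubular coordinates in which $\gamma$ is the segment $I=\{(0,0,z):0\le z\le\ell\}$ and the $x$- and $y$-axes bisect the angles between the sheets. The sheets have defining functions $f_\pm=y\mp x\tan\vartheta(z)+O(x^2)$ with $0<\vartheta<\pi/2$. Use $(f_--f_+)/(2\tan\vartheta)$ and $(f_++f_-)/2$ as new coordinates $x$ and $y$. Then the sheets are exactly $y=\pm x\tan\vartheta(z)$, and the metric is Euclidean along $I$. Near $z=0$ the coordinates are those of \eqref{eq:end}. Near $z=\ell$ the same holds after $z\mapsto\ell-z$ and possibly an exchange of $x$ and $y$.

Let $d>0$ be small and put $\delta=\sqrt d$ and $\lambda=\log(1/d)$. We write $f\lesssim g$ if $f\le C\lambda^Kg$ with $C,K$ independent of $d$. Fix a smooth $\omega\ge1$ with $\omega(u)=1$ for $u\le1$ and $\omega(u)=u$ for $u\ge2$. At both ends replace $th$ by $\lambda^{-1}\omega(\lambda th)$ in \eqref{eq:end}, and call the result $\Sigma_\lambda$. This changes $\Sigma$ only for $\rho\le C/\lambda$. There the second derivatives of the sheets are at most $C/(\lambda\rho)$, so the part $d\le\rho\le C/\lambda$ has energy at most
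\begin{equation}\label{eq:cone}
C\lambda^{-2}\log(1/d)=C/\lambda .
\end{equation}
From now on $\vartheta$ refers to $\Sigma_\lambda$. Then $\tan\vartheta=1/\lambda$ for $z\le1/(t\lambda)$, and $|\vartheta'|+|\vartheta''|\lesssim1$. Moreover $a=\sin\vartheta$ and $b=\cos\vartheta$ are at least $1/(C\lambda)$.

\emph{Step 2: the model.} Scherk's singly periodic minimal surface, in the form used in \cite{Kap}, is the zero set of
\[
F_\vartheta(X,Y,Z)=b^2\cosh(X/b)-a^2\cosh(Y/a)-\cos Z .
\]
On the zero set,
\begin{equation}\label{eq:grad}
|\nabla F_\vartheta|\ge\min(a,b).
\end{equation}
Indeed, $|\nabla F_\vartheta|^2=b^2\sinh^2(X/b)+a^2\sinh^2(Y/a)+\sin^2Z$, so $F_\vartheta$ lies within $2|\nabla F_\vartheta|^2$ of $-2a^2$ or of $2b^2$. With $g=b^2\cosh(X/b)-\cos Z$, the surface is the double graph
\[
|Y|=a\operatorname{arccosh}(g/a^2)=|X|\tan\vartheta+\beta+\mathcal R
\]
over $\{g\ge a^2\}$, where $\beta=2a\log(b/a)$ and
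\[
\mathcal R=a\log\big(1+e^{-2|X|/b}-2b^{-2}e^{-|X|/b}\cos Z\big)+a\log\frac{1+\sqrt{1-a^4/g^2}}2 .
\]
We read off two bounds.
\begin{enumerate}
\item[(i)] For $|X|\ge10b\log\lambda$, the derivatives of $\mathcal R$ of order at most two in $(X,Z,\vartheta)$ are $\lesssim e^{-|X|/2}$.
\item[(ii)] For small $\vartheta$ and $|X|\ge1$, its derivatives of order at most two in $(X,Z)$ are bounded by $Cae^{-|X|}$.
\end{enumerate}
We will define a surface $\Sigma'$ in the $3\delta$-neighborhood of $I$ and then attach it to $\Sigma_\lambda$.

\emph{Step 3: along the curve.} For $6\delta\le z\le\ell-6\delta$ let
\[
\Sigma'=\{F_{\vartheta(z)}(x/d,y/d,z/d)=0\}.
\]
We claim that this is a smooth embedded surface with $|H|\lesssim1$ and area $\lesssim\delta$. In the variables $(X,Y,Z)=(x,y,z)/d$, the metric differs from the Euclidean one by at most $Cd(|X|+|Y|)$, and its first derivatives are at most $Cd$.

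Where $|X|\le11b\log\lambda$, we have $\cosh(X/b)+\cosh(Y/a)\lesssim1$ on $\Sigma'$. So the derivatives of $F_\vartheta$ of order at most two, including those in $\vartheta$, are $\lesssim1$. At a given point, the first and second derivatives of the defining function of $\Sigma'$ therefore differ by $\lesssim d$ from those obtained by freezing $\vartheta$ there. By \eqref{eq:grad}, $\Sigma'$ is smooth in this region and has area $\lesssim d^2$ per period. Since the frozen surface is minimal, the mean curvature is $\lesssim d$ in the scaled variables, that is, $|H|\lesssim1$.

Where $|X|\ge10b\log\lambda$, the surface consists of the graphs of $\pm u$, with
\[
u=|x|\tan\vartheta(z)+d\,\beta(\vartheta(z))+d\,\mathcal R(x/d,z/d,\vartheta(z)).
\]
Let $u_0$ be the same function with $\vartheta$ frozen at a given point. By (i), at that point
\[
|Du|\lesssim1,\quad|Du-Du_0|\lesssim|x|+d,\quad|D^2u-D^2u_0|\lesssim1,\quad|D^2u_0|\lesssim d^{-1}e^{-|x|/2d}.
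\]
The mean curvature is affine in $D^2u$, with lower order terms $\lesssim1$. Its leading coefficients differ by $\lesssim|x|+d$ from those of the Euclidean minimal surface equation, which $u_0$ solves. Hence $|H|\lesssim1+(1+|x|/d)e^{-|x|/2d}\lesssim1$. This proves the claim.

\emph{Step 4: the ends.} Consider $z\le7\delta$. Here the metric is Euclidean and $\vartheta=\arctan(1/\lambda)$ is constant. Let
\[
u_S(w)=da\operatorname{arccosh}\big(g(w/d)/a^2\big).
\]
It is defined outside small holes, which lie within distance $Cad$ of the points $(0,2\pi kd)$, $k\in\mathbb Z$. Let $\eta(w)$ be a $0$-homogeneous cutoff supported in $\mathcal S$, with $\eta=1$ on $\{z\ge2|x|\}$. Let $\kappa$ be a cutoff with $\kappa=0$ on $[0,3]$ and $\kappa=1$ on $[4,\infty)$. Define $\Sigma'=\{|y|=u(w)\}$, where
\[
u=\kappa(\rho/d)\Big(\eta\,u_S+(1-\eta)(v\tan\vartheta+d\beta)\Big)+\big(1-\kappa(\rho/d)\big)\,da ,
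\]
and where the holes with $k\ge1$ are removed from the domain. Near these holes $\eta=\kappa=1$, so $\Sigma'$ is Scherk's surface there. Away from them $u$ is smooth and positive. Thus $\Sigma'$ is smooth and embedded, and it agrees with Step 3 for $6\delta\le z\le7\delta$. We estimate its energy in three regions.
\begin{itemize}
\item Where $\eta=\kappa=1$, we have $H=0$.
\item For $\rho\le4d$ we have $|D^2u|\le Cd^{-1}\lambda^{-1}\log\lambda$, since $g\ge1$ on $\mathcal S\cap\{3\le\rho/d\le4\}$. The energy is at most $C\lambda^{-2}\log^2\lambda$.
\item Elsewhere $u=v\tan\vartheta+d\beta+d\,\eta\,\mathcal R(w/d)$, and $|x|\ge\rho/3\ge d$ where $\eta\neq0$. By (ii), $|D^2u|\le C/(\lambda\rho)$. The energy is at most $C/\lambda$, as in \eqref{eq:cone}.
\end{itemize}
The other end is treated in the same way. For this we let $d\to0$ through values with $\ell/d\in2\pi\mathbb Z$, or with $\ell/d\in\pi+2\pi\mathbb Z$ if $x$ and $y$ are exchanged there. In the latter case we use $F_{\pi/2-\vartheta}(Y,X,Z+\pi)=-F_\vartheta(X,Y,Z)$.

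\emph{Step 5: attaching.} In the shell $\delta\le\dist(\cdot,I)\le3\delta$, the sheets of $\Sigma_\lambda$ are smooth and at distance $\gtrsim\delta$ from each other. The terms with $\mathcal R$ are smaller there than any power of $d$. So $\Sigma'$ is the normal graph over $\Sigma_\lambda$ of a function $f$ with
\[
|f|+\delta|\nabla f|+\delta^2|\nabla^2f|\lesssim d=\delta^2 .
\]
Cut $f$ off across the shell. The result is embedded, and its curvature differs from that of $\Sigma_\lambda$ by $\lesssim1$, on a set of area $\lesssim\delta$.

Altogether, a part of $\Sigma$ whose area and energy tend to zero has been replaced by a surface whose area tends to zero and whose energy is at most $C/\lambda+C\lambda^K\sqrt d$. This tends to zero with $d$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

The sharpness statements are proved in Section~\ref{sec:ex}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
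Fix $U'\Subset U''\Subset U$. Choose smooth symmetric fields $\Gamma^j$ with $\int_{U''}|B-\Gamma^j|^p\dd\mu\to0$. Since $B=B_P$, we have $|B-\Gamma^j_P|\le|B-\Gamma^j|$. Let $\mu_{j,r}$ be given by Proposition~\ref{prop:glue} for $\Gamma^j$.

Let $F$ be either Lipschitz with compact support, or of the form $\zeta(x)|B|^p$ with $\zeta\in C_c(U')$. In the integrals of $F$ over $\mu_{j,r}$ and over $\mu$, replace the second fundamental form by $\Gamma^j_P$. By \eqref{eq:glue}, the error tends to zero if first $r\to0$ and then $j\to\infty$. The new integrand is a continuous function of $(x,P)$, so varifold convergence applies to it. Hence, along a diagonal sequence, the images of the measures under $x\mapsto(x,P,B)$ converge weakly, together with their local $p$-th moments in $B$. This is strong convergence in $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branched}]
By Lemma~\ref{lem:density}, $\spt\mu$ is compact, so we may take $U'\supset\spt\mu$. It remains to show that each varifold $\mu_r$ from Proposition~\ref{prop:glue} is induced by a smooth branched immersion. We use the notation of its proof.

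Put $Q_{\{j\}}=[j-\frac38,j+\frac38]$ and $Q_{[j,j+1]}=[j+\frac38,j+\frac58]$. For $|q|<\frac18$, the boxes $Q_\sigma=q+\prod_iQ_{\sigma_i}$ tile $\R^n$ and satisfy $Q_\sigma\subset O_\sigma$. By Sard's theorem we can choose $q$ so that all the surfaces $S_c$ are transverse to all faces of the tiling. Then $S_c\cap Q_\sigma$ is a compact surface with corners. Take the disjoint union of $k(c)$ copies of it, for all $\sigma$ and all clusters $c$ over $\sigma$.

Two boxes with a common facet are $Q_\sigma$ and $Q_\tau$, with $\sigma\subset\tau$ of codimension one. Suppose that $S_{c'}$, with $c'$ over $\tau$, meets this facet. By \eqref{eq:add}, there is a bijection between the copies of $S_{c'}$ and the copies of the $S_c$ with $c[\tau]=c'$. By \eqref{eq:merge}, all these surfaces coincide near the facet. Choose such a bijection and glue along the facet accordingly.

Every edge is glued to exactly one other edge, so we obtain a closed surface with a map to $\R^n$ inducing $\mu_r$. Away from the corners, the map is locally a homeomorphism onto a piece of some $S_c$. A corner lies in four boxes, belonging to faces $\sigma\subset\tau_1,\tau_2\subset\rho$. All the pieces glued cyclically around it belong to the same cluster $c'$ over $\rho$. So near the corner the map is a finite covering of a disc in $S_{c'}$, branched at most over the center. In a suitable local coordinate it is $\zeta\mapsto\zeta^k$ followed by an embedding.
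\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedded}]
By Theorem~\ref{thm:branched}, it suffices to treat a smooth branched immersion. For $n\ge4$ apply Lemma~\ref{lem:high}. For $n=3$, Lemma~\ref{lem:generic} reduces us to a generic surface.

Suppose that sheets $S_1,S_2,S_3$ meet at a triple point $q$. By Lemma~\ref{lem:cut}, cut the curve $S_1\cap S_2$ on both sides of $q$, close to $q$. This produces a short double curve through $q$ that joins two ends. Resolve it by Lemma~\ref{lem:scherk}, and perturb $S_3$ near $q$ to be transverse to the resulting embedded surface. The new surface is generic and has one triple point fewer. After finitely many steps there are none.

Now cut each closed double curve once. The double curves are then pairwise disjoint simple arcs joining ends, and each end lies on one of them. Resolving all of them gives a smooth closed embedded surface. Every step was at no cost.
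\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The normal cycle and Gauss--Bonnet}

\begin{proof}[Proof of Corollary~\ref{cor:GB}]
The unit normal bundle of a $C^2$ submanifold $S$ has dimension $n-1$. It carries a canonical orientation, which for smooth $S$ is that of the boundary of a thin tube. The integral over it of a compactly supported $(n-1)$-form $\omega$ on $U\times\mathbb S^{n-1}$ equals $\int_SF_\omega(x,P,B)\dd\Hd^m$. Here $F_\omega$ is continuous, and is a polynomial of degree at most $m$ in $B$. Define
\[
\mathcal N_\mu(\omega)=\int F_\omega(x,P,B)\dd\mu .
\]
By Theorem~\ref{thm:locality} and $B\in L^m$, this is an integer rectifiable current. For locally smooth varifolds it has no boundary, by Stokes' theorem and a partition of unity. Since $|F_\omega|\le C(1+|B|^m)$, Theorem~\ref{thm:general} gives $\partial\mathcal N_\mu=0$.

The push-forward of $\mathcal N_\mu$ to $\mathbb S^{n-1}$ is therefore an integer rectifiable cycle of top dimension. By the constancy theorem, it is an integer multiple of the sphere. The Jacobian of the projection to $\mathbb S^{n-1}$ is $\pm\det_P\langle B,\nu\rangle$ with a fixed sign, so this integer is $\pm\chi(\mu)$. For $m=2$, the inner integral in the definition of $\chi(\mu)$ equals $\Hd^{n-1}(\mathbb S^{n-1})K/(2\pi)$.
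\end{proof}

\subsection{Equivalence of variational problems}

The ambient and the smooth formulations have the same infima in the following constrained problems, whatever the size of the energy.

\begin{cor}
Let $\Omega\subset\R^n$ be open and $a>0$. Let $\mathcal V$ be the class of integral curvature $2$-varifolds with compact support in $\Omega$, mass $a$, and $B\in L^2$.
\begin{enumerate}
\item The infimum of $\W$ over $\mathcal V$ equals its infimum over the smooth closed embedded surfaces in $\mathcal V$.
\item If $F$ is continuous and $|F|\le C(1+|B|^2)$, the infimum of $\int F(x,P,B)\dd\mu$ over $\mathcal V$ equals its infimum over the smooth branched immersions in $\mathcal V$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:embedded} or Theorem~\ref{thm:branched}, with supports in a fixed compact subset of $\Omega$. Restore the mass by dilations whose factors tend to $1$.
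\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Infinitely many branch points}

We iterate a branch point of the kind used in \cite{AGP} and \cite[\S6.3]{RS}. Let $V_0(w)$ be smooth and positive off the segment $\{0\}\times[-1,1]$. Let it be a rigid copy of $hv$ near the two endpoints, and $|x|$ times a positive smooth function near the other points of the segment. Multiply it by a cutoff that equals $1$ for $\rho\le2$ and vanishes for $\rho\ge3$, and call the result $V$.

Take a smooth sphere with a flat part and Willmore energy close to $4\pi$, and count it twice. In the flat part choose disjoint discs of radii $3r_i$ with centers $w_i$ converging to a point. Over the $i$-th disc, replace the two sheets by the graphs of $\pm r_i^2V((w-w_i)/r_i)$. The resulting varifold $\mu$ has bounded curvature and quadratic area growth. It is locally smooth except at the ends and at their single accumulation point. Cutting off first near an isolated exceptional point, and then near the accumulation point, shows that \eqref{eq:def} holds everywhere. If $\sum r_i^2$ is small, then $\W(\mu)<8\pi+\varepsilon$.

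Suppose that $\mu$ is induced by a $W^{2,2}$-conformal immersion of a closed surface with finitely many branch points. Then some end $q$ is the image of an unbranched point. As $H$ is bounded, the immersion is a $C^1$ embedding near that point; see \cite[\S6.3]{RS}. By \eqref{eq:end}, its image is the graph of a $C^1$ function $u$ with $|u|=thv$ near $w=0$. The complement of the ray in a small disc is connected, so $u$ has one sign there. Thus $thv$ is $C^1$, which is false across the ray. This completes the proof of Theorem~\ref{thm:branched}.

For $p>2$, limits of unbranched closed surfaces in $\R^3$ with bounded area and bounded $L^p$ curvature are locally finite sums of $C^1$ graphs \cite{Lan}. So the same example shows that the branch points in Theorem~\ref{thm:branched} are then necessary.

\subsection{Sharpness of the hypotheses}\label{sec:further}

Take a closed convex surface of revolution that is smooth except at a tip, near which it is a round cone of total angle $2\pi\beta$, $0<\beta<1$. It is a curvature varifold with $B\in L^p$ for all $p<2$. Its Gauss curvature is bounded, and $\int K\dd\mu=2\pi(1+\beta)\notin2\pi\mathbb Z$. This proves the sharpness in Corollary~\ref{cor:GB}.

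The standard double bubble is an integral varifold with $\W=6\pi$ \cite[\S6.1]{RS}. Its singular circle is a nonzero boundary modulo $2$. By White's theorem \cite{Wh}, a varifold limit of closed surfaces with bounded area and bounded first variation has no boundary modulo $2$. So Theorem~\ref{thm:embedded} fails for general integral varifolds with $H\in L^2$.

\appendix
\section{}\label{app}

We state the two results on varifolds on which the proofs rely.

\begin{theorem}\label{thm:locality}
Let $\mu$ be an integral curvature $m$-varifold. There are countably many $m$-dimensional $C^2$ submanifolds $M_k$ covering $\mu$-almost all of $U$ such that, at $\mu$-almost every $x\in M_k$, we have $P(x)=T_xM_k$ and $A(x)$ is the tangential derivative of $y\mapsto T_yM_k$.
\end{theorem}

The submanifolds exist for every integral varifold of locally bounded first variation \cite[Theorem 4.8]{M1}. The tensor $A$ is almost everywhere the approximate tangential derivative of $P$, by \cite[Theorem 5.4]{Man} or \cite[Theorems 11.2 and 15.6]{M2}. The statement follows because approximate derivatives agree almost everywhere on the set where two functions agree.

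\begin{lemma}\label{lem:density}
Let $\mu$ be an integral $m$-varifold in $U$ with generalized mean curvature $H\in L^p_{\rm loc}(\mu)$, $p\ge m$, and let $U''\Subset U$. There are $C,r_0>0$ such that for $x\in U''\cap\spt\mu$ and $r\le r_0$:
\begin{enumerate}
\item $\mu(\Ball_r(x))\ge C^{-1}r^m$, see \cite[8.3]{All};
\item $\mu(\Ball_r(x))\le Cr^m$ if $p>m$ or $m=2$, see \cite[\S17]{Sim83} and \cite[Appendix A]{KS}.
\end{enumerate}
If $m=2$, $U=\R^n$ and $\mu(\R^n)+\W(\mu)<\infty$, then $\spt\mu$ is compact \cite[Appendix A]{KS}.
\end{lemma}

\end{document}
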